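\documentclass[12pt]{article}
\usepackage{mathptmx}
\usepackage{latexsym,amsmath,amssymb,amsfonts,amsthm}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\dil}{\mathrm{dil}_2}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Area decreasing maps and Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that an area decreasing map from a closed $m$-dimensional manifold with $Ricci\geq m-1$ to the unit sphere $S^n$ is homotopic to a constant, for all but finitely many pairs $(m,n)$, and in particular whenever $m-n\neq1,2$. For the remaining pairs $Ricci\geq m+1$ is enough. The bound $1$ on the dilation of areas is optimal, and we describe the case of equality. For $m\geq4$ we obtain the same conclusion for maps into compact Lie groups and compact Hermitian symmetric spaces of curvature at most $1$. For these targets, this removes the assumptions on the sectional curvature of the domain from the homotopy theorems obtained by mean curvature flow. The homotopy is given by a weighted Coulomb gauge, which we control by a Harnack inequality.
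\end{abstract}

\section{Introduction}

Let $(\Sigma_1,g_1)$ be a closed connected Riemannian manifold of dimension $m\geq2$, and $f:\Sigma_1\to\Sigma_2$ a smooth map into a Riemannian manifold $(\Sigma_2,g_2)$ of dimension $n$. We denote by $K_i$ and $Ricci_i$ the sectional and Ricci curvatures of $\Sigma_i$. If $\lambda_1^2\geq\dots\geq\lambda_m^2$ are the eigenvalues of $f^*g_2$, the $2$-dilation of $f$ is
$$\dil(f)=\max_{\Sigma_1}\lambda_1\lambda_2 .$$
The map is area decreasing if $\dil(f)<1$. This condition puts no bound on $\lambda_1$.

Answering a question of Gromov \cite{gr}, Tsui and Wang \cite{tw} proved that area decreasing maps between unit spheres are null-homotopic. Following Wang \cite{w}, they deformed the graph of $f$ by mean curvature flow. Li and Salavessa \cite{ls} used the flow of spacelike graphs to treat variable curvature. For $K_1>0$ they showed that $f$ is null-homotopic if $f^*g_2<\rho g_1$, where $\rho=\min K_1/\sup K_2^+$. Area decreasing maps in variable curvature were then studied in \cite{ll,ss,ass,ttw,ltw}. For $m\geq4$, each of these papers assumes more than a Ricci bound on $\Sigma_1$, namely a bound on its sectional, bi-Ricci or isotropic curvature. The reason is that the flow traces the curvature tensor with the metric of the graph, and not with $g_1$.

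Lee and Wan \cite{lw} needed only a Ricci bound on $\Sigma_1$, using the harmonic map flow. They assume $\lambda_1^2+\lambda_2^2\leq2$, and they remark that area non-increasing maps seem to be out of reach of that flow. Llarull's theorem \cite{lla} applies to such maps under a scalar curvature bound, but it concerns only the degree, and $\Sigma_1$ must be spin. Our main result is that a Ricci bound controls the whole homotopy class, with the constant of Tsui and Wang.

\begin{theorem}\label{t1}
There is an integer $n_0$ with the following property. Assume $Ricci_1\geq m-1$, and let $f:\Sigma_1\to S^n$ be a smooth map into the unit sphere with $\dil(f)\leq1$. If $m-n\in\{1,2\}$, assume also that $n\leq3$ or $n\geq n_0$. Then one of the following holds:\\[2mm]
$(1)$~ $f$ is homotopic to a constant map.\\[1mm]
$(2)$~ $m=n$, $\Sigma_1$ is a unit sphere, and $f$ is an isometry if $n\geq3$, or an area preserving diffeomorphism if $n=2$.
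\end{theorem}

\noindent
We do not assume that $\Sigma_1$ is spin, orientable or simply connected. We call \emph{exceptional} the finitely many pairs with $m-n\in\{1,2\}$ and $4\leq n<n_0$. We have not been able to reach the constant $m-1$ for them, but the loss is small:

\begin{corollary}\label{c1}
If $Ricci_1>0$ and $f:\Sigma_1\to S^n$ is not null-homotopic, then
$$\dil(f)\geq\frac{\min Ricci_1}{m-1}$$
unless $(m,n)$ is exceptional. For all $m$ and $n$, $\dil(f)\geq\min Ricci_1/(m+1)$.
\end{corollary}

\noindent
The identity of $S^n$ gives equality. The bound is also asymptotically optimal for each fixed $k=m-n\geq2$. Indeed, for small $r$ the projection $S^n\times S^k(r)\to S^n$ has $2$-dilation $1$, and $\min Ricci_1=n-1$. By the examples of Guth \cite{gu}, areas cannot be replaced by volumes of dimension three. The method applies to other targets:

\begin{theorem}\label{t2}
Assume $m\geq4$ and $Ricci_1\geq m-1$. Let $\Sigma_2$ be a compact connected Lie group with a bi-invariant metric, or a Hermitian symmetric space of compact type, with $n\geq2$ and $K_2\leq1$. If $\dil(f)<1$, or if $\dil(f)\leq1$ and $n<m$, then $f$ is null-homotopic.
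\end{theorem}

\noindent
This includes the complex projective spaces and Grassmannians. We do not know whether the conclusion holds for every $\Sigma_2$ with $K_2\leq1$.

We use no flow. The map $f$ defines a path of connections whose curvature is bounded by $\dil(f)$ alone. A path of the same kind is used in the spectral flow proof of Llarull's theorem \cite{lsw}. Along it we continue a Coulomb gauge, an idea due to Uhlenbeck \cite{u}. Since the curvature is not small, we weight the gauge equation by the ground state $a$ of a Schr\"odinger operator. In the simplest case this gives the equations of harmonic maps into a cone (compare \cite{lin}), with an eigenvalue term. A Bochner formula shows that the eigenvalue cannot cross a certain level. For scalar magnetic Laplacians, a gap of this type was found in \cite{elmp}. The main new steps are a lower bound for $a$ that holds all the way up to that level, and a choice of potential that compensates for the excess curvature of $SO(n+1)$.

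The paper is arranged in the following way. Section 2 describes the connections. In section 3 we introduce the gauge equations and derive the Bochner formula. Section 4 contains the Harnack inequality and the a priori estimates, and in section 5 we construct the homotopy. Theorem \ref{t2} is proved in section 6. In section 7 we treat the sphere, and prove theorem \ref{t1} and corollary \ref{c1}. In sections 3 to 7 we assume $Ricci_1\geq m-1$.

\section{Connections associated with a map}

Let $G$ be a compact matrix group, not necessarily connected, with an Ad-invariant inner product $\la\,,\ra$ on its Lie algebra $\g$. Indices refer to an orthonormal frame $e_1,\dots,e_m$ of $\Sigma_1$, and repeated indices in tensor expressions are summed. Given $\phi:\Sigma_1\to G$, set $\omega=\phi^{-1}d\phi$. For $s\in[0,1]$ and $u:\Sigma_1\to G$ we consider the connection form
\begin{equation}\label{A}
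A=u^{-1}du+s\,u^{-1}\omega u .
\end{equation}
Its curvature is
\begin{equation}\label{F}
F_{ij}=\nabla_iA_j-\nabla_jA_i+[A_i,A_j]=-s(1-s)\,u^{-1}[\omega_i,\omega_j]u .
\end{equation}
Let $c=\dil(f)\leq1$. We choose $G$ and $\phi$ in one of three ways.

(I) If $\Sigma_2$ is a Lie group, we take $G=\Sigma_2$ and $\phi=f$. The condition $K_2\leq1$ means
\begin{equation}\label{ad}
|[\xi,\eta]|\leq2|\xi\wedge\eta|\qquad\mbox{for all }\xi,\eta\in\g .
\end{equation}

(II) If $\Sigma_2$ is Hermitian symmetric, $G$ is its isometry group and $\phi(p)$ is the geodesic symmetry at $f(p)$. Then $\omega(X)=-2\tilde X$, where $\tilde X$ is the infinitesimal transvection at $f(p)$ with value $df(X)$. Let $(\,,)$ be the invariant inner product on $\g$ that extends $g_2$. The squared norm of $[\tilde X,\tilde Y]$ for $(\,,)$ is $K_2|df(X)\wedge df(Y)|^2$. Each simple ideal has a noncompact long root $\alpha$, whose root plane has curvature $(\alpha,\alpha)$. So all roots have length at most $1$. We take $\la\,,\ra=\frac14(\,,)$, and (\ref{ad}) holds again.

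(III) If $\Sigma_2=S^n$, we take in the same way $G=O(n+1)$, $\phi=2ff^T-I$ and $\la\xi,\eta\ra=\frac18\tr(\xi^T\eta)$. Now (\ref{ad}) fails for $n\geq3$. However, $F(X,Y)$ is conjugate to $\pm4s(1-s)\,df(X)\wedge df(Y)$, and (\ref{ad}) holds when $\xi$ is a simple bivector. In a frame of eigenvectors of $f^*g_2$, the $F_{ij}$ with $i<j$ are mutually orthogonal and of norm at most $\frac12$. Hence
\begin{equation}\label{orth}
\sum_{i,j}\la F_{ij},\xi\ra^2\leq\tfrac12|\xi|^2\qquad\mbox{for all }\xi\in\g .
\end{equation}

In all three cases, at each point there is an orthogonal projection $\Pi$ of rank at most $n$ such that
\begin{equation}\label{Fb}
|F(X,Y)|\leq\tfrac c2\,|\Pi X\wedge\Pi Y|,\qquad\|\ad F(X,Y)\|\leq2|F(X,Y)| .
\end{equation}
Therefore
\begin{equation}\label{Fs}
\sum_i|F(e_i,Y)|^2\leq\tfrac{c^2(n-1)}4|\Pi Y|^2 ,
\end{equation}
and for a unit vector $X$,
\begin{equation}\label{Fg}
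\big(\la F(X,e_j),F(X,e_l)\ra\big)_{jl}\ \mbox{ has rank }\leq n-1\mbox{ and eigenvalues in }[0,\tfrac14].
\end{equation}
These inequalities remain true if $n$ is increased, or replaced by $\min\{m,n\}$.

\begin{lemma}\label{pair}
For any $A_1,\dots,A_m\in\g$ and any covector $w$,
$$\big|\tfrac12\la F_{ij},[A_i,A_j]\ra+2w_i\la F_{ij},A_j\ra\big|\leq\tfrac{n-1}2\big(|A|^2+|w|^2\big).$$
\end{lemma}
\noindent{\em Proof.} Use a frame adapted to $\Pi$, and put $z_i^2=|A_i|^2+w_i^2$. Fix $i\neq j$, and split $A_i,A_j$ into parts parallel and orthogonal to $F_{ij}$. By (\ref{Fb}),
\begin{align*}
\big|\tfrac12\la F_{ij},&[A_i,A_j]\ra+w_i\la F_{ij},A_j\ra-w_j\la F_{ij},A_i\ra\big|\\
&\leq|F_{ij}|\big(|A_i^\perp||A_j^\perp|+|w_i||A_j^\parallel|+|w_j||A_i^\parallel|\big)\leq\tfrac12z_iz_j .
\end{align*}
Now sum over $i\neq j$ with $i,j\leq n$.\qed

\section{$\Delta(a^2b)$}

Let $\Phi$ be a smooth convex $O(m)$-invariant function on symmetric $m\times m$ matrices, with $\Phi'\geq I$ and $\Phi(\Gamma)\geq\la\Phi'(\Gamma),\Gamma\ra$ everywhere. We evaluate it at the Gram matrix $\Gamma_{ij}=\la A_i,A_j\ra$ and write
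$$T=\Phi'(\Gamma),\qquad P_j=T_{jl}A_l,\qquad x=\la T,\Gamma\ra\geq|A|^2,\qquad h=\Phi-x .$$
By convexity $0\leq h\leq\Phi(0)$. The matrices $\Gamma$ and $T$ commute. Their eigenvalues $\gamma_j$ and $\tau_j$ are ordered in the same way, and $\gamma_j=\gamma_l$ implies $\tau_j=\tau_l$.

We look for $u$, a function $a>0$ with $a^2$ of mean value $1$, and a number $\lambda$, such that
\begin{equation}\label{sys}
\dv(a^2A)=0,\qquad\Delta a=(\Phi-\lambda)a .
\end{equation}
Set $w=d\ln a$ and $b=\Phi+|w|^2$. Then
\begin{equation}\label{a2}
\tfrac12\Delta a^2=a^2(b-\lambda).
\end{equation}
In particular $\lambda$ is the mean value of $a^2b$, so $\lambda\geq0$.

Let $H$ be half of the Hessian of $A\mapsto\Phi(\Gamma)$. For a $\g$-valued covector $V$,
\begin{equation}\label{H}
H(V)=T_{jl}\la V_j,V_l\ra+\tfrac12\Phi''(\dot\Gamma,\dot\Gamma),\qquad\dot\Gamma_{jl}=\la V_j,A_l\ra+\la V_l,A_j\ra .
\end{equation}
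We define
\begin{align*}
Z_i&=\la F_{ij},P_j\ra,&\mathcal F&=\tfrac12\la F_{ij},[A_i,P_j]\ra+2w_iZ_i,\\
\mathcal C&=\tfrac14\la[A_i,A_j],[A_i,P_j]\ra,&\mathcal Q&=\Phi^2-|T\Gamma|^2-\mathcal C,
\end{align*}
and $\mathcal H=\frac14\sum_iH(F(e_i,\cdot))$. In the next formula the derivatives of $F$, over which we have no control, occur only in a divergence.

\begin{proposition}\label{boch}
A solution of $(\ref{sys})$ satisfies
$$\tfrac12\Delta(a^2b)-\dv(a^2Z)\geq a^2\Big\{\frac{(\lambda-h)^2}m+(m-1)(b-h)-\lambda b+\mathcal Q+\mathcal F-\mathcal H\Big\}.$$
\end{proposition}
\noindent{\em Proof.} The connection $D=\nabla+\frac12\ad A$ is metric, and its curvature on $\g$ is $\ad(\frac12F_{ij}-\frac14[A_i,A_j])$. We have $D_iA_j=S_{ij}+\frac12F_{ij}$ with $S$ symmetric, and $D_iA_i=-2w_iA_i$. Moreover,
\begin{equation}\label{dPhi}
\tfrac12\nabla_i\Phi=\la S_{ij},P_j\ra+\tfrac12Z_i,\qquad\tfrac12\nabla_i\Phi-Z_i=\la D_jA_i,P_j\ra .
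\end{equation}
Put $\mathcal S=\sum_iH(S(e_i,\cdot))$. Since $P$ is half of the gradient of $A\mapsto\Phi(\Gamma)$, the chain rule gives $\la D_jA_i,D_iP_j\ra=\mathcal S-\mathcal H$. Commuting derivatives,
$$D_iD_jA_i=-2D_j(w_iA_i)+(Ricci_1)_{jl}A_l+\big[\tfrac12F_{ij}-\tfrac14[A_i,A_j],A_i\big].$$
So the divergence of the second identity in (\ref{dPhi}) is
$$\tfrac12\Delta\Phi-\dv Z=\mathcal S-\mathcal H-2\la\nabla w,T\Gamma\ra-\la w,\nabla\Phi\ra+\la Ricci_1,T\Gamma\ra+\mathcal F-\mathcal C .$$
From $\dv\,w=\Phi-\lambda-|w|^2$ we get
$$\tfrac12\Delta|w|^2=|\nabla w|^2+\la w,\nabla\Phi\ra-2\nabla w(w,w)+Ricci_1(w,w).$$
By (\ref{a2}) and (\ref{dPhi}), the left side of the proposition divided by $a^2$ equals
$$\tfrac12\Delta b-\dv Z+4w_i\la S_{ij},P_j\ra+4\nabla w(w,w)+b(b-\lambda).$$
Substituting and completing the square in $\nabla w$, this becomes
\begin{align}
&|\nabla w+w\otimes w-T\Gamma|^2+\la Ricci_1,T\Gamma+w\otimes w\ra-\lambda b+\mathcal Q+\mathcal F-\mathcal H\nonumber\\
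&\qquad+2h|w|^2+\big\{\mathcal S+4w_i\la S_{ij},P_j\ra+2x|w|^2+2T\Gamma(w,w)\big\}.\label{block}
\end{align}
The tensor in the first term has trace $h-\lambda$, and the second term is at least $(m-1)(b-h)$. It remains to show that the expression in braces is nonnegative.

Diagonalize $\Gamma$, and let $\hat A_l=A_l/|A_l|$, or $\hat A_l=0$ if $A_l=0$. Define a nonnegative quadratic form on $\g$ by $q(\xi)=\sum_l\tau_l\la\xi,\hat A_l\ra^2$. Let $\theta_{jl}=(\tau_j-\tau_l)/(\gamma_j-\gamma_l)\geq0$, or $\theta_{jl}=0$ if $\gamma_j=\gamma_l$. By convexity and the formula for the Hessian of a function of the eigenvalues (\cite{an}, Theorem 5.1), $\Phi''(\dot\Gamma,\dot\Gamma)\geq2\sum_{j<l}\theta_{jl}\dot\Gamma_{jl}^2$. With $v_{jl}=\la V_j,\hat A_l\ra$ we obtain
\begin{align*}
H(V)-\sum_jq(V_j)&\geq\sum_{j<l}\theta_{jl}\big\{(\gamma_j-\gamma_l)(v_{jl}^2-v_{lj}^2)+(\sqrt{\gamma_l}\,v_{jl}+\sqrt{\gamma_j}\,v_{lj})^2\big\}\\
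&=\sum_{j<l}\theta_{jl}(\sqrt{\gamma_j}\,v_{jl}+\sqrt{\gamma_l}\,v_{lj})^2\geq0 .
\end{align*}
Hence the expression in braces in (\ref{block}) is at least $\sum_{i,j}q(S_{ij}+w_iA_j+w_jA_i)\geq0$.\qed\\

For a number $\sigma>0$ set
$$\Lambda=\sigma+\tfrac14,\qquad\zeta=\tfrac34(m-1)-\sigma,$$
$$\mathcal N=\zeta(x+|w|^2)+\tfrac m4\sigma-(m-\tfrac12-\zeta)h+\mathcal Q-|\mathcal F|-\mathcal H .$$
We say that $(\Phi,\sigma)$ is \emph{admissible} if
\begin{equation}\label{ad1}
\Phi(0)<\Lambda\leq\min\big\{\tfrac{m-1}2,\tfrac{(m-1)^2}8\big\},
\end{equation}
and if there is $\delta>0$ such that, for all values of $A$ and $w$ and all $F$ given by (\ref{F}),
\begin{equation}\label{ad2}
\mathcal Q\geq h^2,\qquad|Z|^2\leq\sigma x,\qquad\mathcal N\geq\delta .
\end{equation}
These are algebraic conditions. We verify them in sections 6 and 7.

\begin{corollary}
If $(\Phi,\sigma)$ is admissible, a solution of $(\ref{sys})$ satisfies, with $W=a^2(Z-\frac12w)$,
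\begin{equation}\label{main}
\tfrac12\Delta(a^2b)\geq\dv W+a^2\big\{(\Lambda-\lambda)b+\tfrac m4(b-\Lambda)+\delta\big\},\qquad|W|\leq a^2\sqrt{\Lambda b}.
\end{equation}
\end{corollary}
\noindent{\em Proof.} By (\ref{a2}), $\dv(a^2Z)=\dv W+\frac12a^2(b-\lambda)$. Insert this and $(\lambda-h)^2/m\geq\frac12(\lambda-h)-\frac m{16}$ in proposition \ref{boch}, and use $\mathcal N\geq\delta$. The bound on $W$ follows from $\sqrt{\sigma x}+\frac12|w|\leq\sqrt{\Lambda(x+|w|^2)}$.\qed

\section{A Harnack inequality}

We shall integrate (\ref{main}) against a function that is built on the cone over $\Sigma_1$.

\begin{lemma}\label{kernel}
Let $d=\frac{m-1}2$ and $0<\ell\leq d^2$. Let $\varphi>0$ be a finite sum of eigenfunctions of $\Delta$, with mean value $1$. There are smooth nonnegative functions $\nu,\mu,v_+,v_-$ on $\Sigma_1$ such that
$$(\ell-\Delta)\nu=\varphi,\qquad(\ell-\Delta)\mu=v_++v_-,$$
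$$\nu=\tfrac12v_++\tfrac m4\mu,\qquad|\nabla\mu|^2\leq v_+v_-,\qquad\mu\geq c_0,$$
where $c_0>0$ depends only on $m$.
\end{lemma}
\noindent{\em Proof.} Write $\varphi=\sum_l\varphi_l$, with $\varphi_0=1$ and $\Delta\varphi_l=(d^2-\alpha_l^2)\varphi_l$. Here $\alpha_0=d$, and $\alpha_l\geq d+1$ for $l\geq1$ by the Lichnerowicz estimate. Let $I_\alpha,K_\alpha$ be the modified Bessel functions. For $z>0$ set
$$U=\sum_lI_{\alpha_l}(z)\varphi_l,\qquad E=z^{-d}U .$$
The cone metric $dz^2+z^2g_1$ has nonnegative Ricci curvature, and $\Delta_CE=E$ for its Laplacian. By the Bochner formula, $\chi=|\nabla^CE|-E$ satisfies $\Delta_C\chi\geq\chi$ weakly. The function $\Theta=z^{-d}(I_d+K_d)$ is a positive solution of $\Delta_C\Theta=\Theta$.

As $z\to0$, $\chi$ stays bounded and $\Theta\to\infty$. As $z\to\infty$, all the $I_\alpha$ and $I_\alpha'$ are asymptotic to $e^z/\sqrt{2\pi z}$, so both $E/\Theta$ and $|\nabla^CE|/\Theta$ tend to $\varphi$. Thus $\chi/\Theta\to0$ uniformly at both ends. The maximum principle gives $\chi\leq0$, that is,
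\begin{equation}\label{grad}
\sqrt{E_z^2+z^{-2}|\nabla E|^2}\leq E .
\end{equation}

Let $\vartheta=z\partial_z$, $\beta=\sqrt{d^2-\ell}\in[0,d)$ and $K=K_\beta$. For $\mathcal L=\vartheta^2-z^2-\beta^2$ we have $\mathcal LK=0$ and $\mathcal LU=(\ell-\Delta)U$. Put $L_\pm=z+\frac12\pm\vartheta$ and
$$J(z)=2e^zz^{1/2}\int_z^\infty e^{-y}y^{-3/2}K(y)\,dy>0 .$$
Then $L_-J=2K$, and
$$L_-L_+=\tfrac14-\beta^2-\mathcal L,\qquad L_+L_-=\tfrac14-\beta^2-\mathcal L+2z .$$
So $2L_+K-(\frac14-\beta^2)J$ is in the kernel of $L_-$, which is spanned by $e^zz^{1/2}$. It decays at infinity, hence it vanishes. This means that $\mathcal LJ=2zJ$. We define
$$\nu=\int_0^\infty UK\,\frac{dz}z,\qquad\mu=\int_0^\infty UJ\,\frac{dz}z,\qquad v_\pm=\int_0^\infty(E\pm E_z)z^dJ\,dz .$$
As $z\to0$, $U$ and $\vartheta U$ are $O(z^d)$, while $K,J,\vartheta K,\vartheta J$ are $O(z^{-\beta}|\ln z|)$. As $z\to\infty$, $K\sim e^{-z}\sqrt{\pi/2z}$, $J=O(e^{-z}z^{-3/2})$ and $\vartheta J=O(e^{-z}z^{-1/2})$. So the integrals converge. When we integrate by parts, the only boundary term that survives is $\lim_{z\to\infty}(K\vartheta U-U\vartheta K)=\varphi$. We obtain $(\ell-\Delta)\nu=\varphi$ and
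$$(\ell-\Delta)\mu=\int_0^\infty2UJ\,dz=v_++v_-,\qquad v_+=\int_0^\infty U(z-d-\vartheta)J\,\frac{dz}z=2\nu-\tfrac m2\mu .$$
By (\ref{grad}), $v_\pm\geq0$ and $|\nabla E|\leq z\sqrt{(E+E_z)(E-E_z)}$. The Cauchy--Schwarz inequality then gives $|\nabla\mu|^2\leq v_+v_-$. Finally, (\ref{grad}) gives $E\geq e^{-z}E(0)$, where $E(0)>0$ depends only on $m$. Since $K_\beta\geq K_0$, we get $\mu\geq c_0$.\qed

\begin{proposition}\label{apriori}
Let $(\Phi,\sigma)$ be admissible. Then:\\[2mm]
$(1)$~ No solution of $(\ref{sys})$ has $\lambda=\Lambda$.\\[1mm]
$(2)$~ The solutions with $\lambda<\Lambda$ and $s\in[0,1]$ satisfy $a^2\geq2\delta c_0$, and $(u,a)$ is uniformly bounded in $C^k$ for every $k$.\\[1mm]
$(3)$~ If $\lambda<\Lambda$ and $s\in\{0,1\}$, then $A=0$.
\end{proposition}
\noindent{\em Proof.} (1) If $\lambda=\Lambda$, integration of (\ref{main}) and (\ref{a2}) gives $0\geq\delta$.

(2) By (\ref{ad1}) we may apply lemma \ref{kernel} with $\ell=2(\Lambda-\lambda)$. We multiply (\ref{main}) by $\mu$ and integrate by parts, using
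$$\tfrac12\Delta\mu=(\Lambda-\lambda)\mu-\tfrac12(v_++v_-),\qquad\la W,\nabla\mu\ra\leq\tfrac12a^2(bv_-+\Lambda v_+).$$
The terms containing $v_-$ and $\Lambda-\lambda$ cancel, and we are left with
$$0\geq\int a^2(b-\Lambda)\big(\tfrac12v_++\tfrac m4\mu\big)+\delta\int a^2\mu=\int a^2(b-\Lambda)\nu+\delta\int a^2\mu .$$
By (\ref{a2}), $a^2(b-\Lambda)=-\frac12(\ell-\Delta)a^2$. Therefore $\int a^2\varphi\geq2\delta c_0\int a^2$. The functions $\varphi$ of lemma \ref{kernel} are uniformly dense among positive continuous functions of mean value $1$. Hence $a^2\geq2\delta c_0$.

In the rest of the proof $C$ may depend on $\Sigma_1$ and $f$, but not on the solution. Since $\Delta a\geq-\Lambda a$, we have $a\leq e^\Lambda e^\Delta a\leq C$. By (\ref{main}), $\Delta(a^2b)\geq2\,\dv W-C$. The Green representation formula then gives $\max(a^2b)\leq C+C\sqrt{\max(a^2b)}$. Thus $A$ and $w$ are bounded, and so is $du$. The equations $\dv A=-2w_iA_i$ and $\Delta a=(\Phi-\lambda)a$ express $\Delta u$ and $\Delta a$ as smooth functions of $u,a$ and their first derivatives. Elliptic estimates bound all higher derivatives.

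(3) Here $F=0$. We integrate proposition \ref{boch}, using $\mathcal Q\geq h^2\geq2\lambda h-\lambda^2$ and $\int a^2b=\lambda\int a^2$. This gives
$$0\geq(m-1-2\lambda)\int a^2(b-h).$$
Since $2\lambda<m-1$ and $b-h\geq|A|^2$, we get $A=0$.\qed

\section{Existence of the homotopy}

Fix $p_0\in\Sigma_1$ and let $\phi_0=\phi(p_0)$.

\begin{proposition}\label{homot}
In each of the cases $(I)$, $(II)$ and $(III)$, if an admissible pair $(\Phi,\sigma)$ exists, then $f$ is null-homotopic.
\end{proposition}
\noindent{\em Proof.} For large $k$, let $\mathcal M$ be the Hilbert manifold of null-homotopic maps $u:\Sigma_1\to G$ of Sobolev class $H^{k+2}$ with $u(p_0)=1$. Given $(u,s)\in\mathcal M\times[0,1]$, let $\lambda$ be the first eigenvalue of $-\Delta+\Phi$, and $a$ its normalized positive eigenfunction. They depend smoothly on $(u,s)$, because $\lambda$ is simple. On the open set where $\lambda<\Lambda$ we define
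$$\mathcal G_s(u)=\dv(a^2A).$$
It takes values in the space of $\g$-valued $H^k$ functions with mean value zero.

The derivative of $\mathcal G_s$ in the direction $u\xi$ is $\dv(a^2d\xi)$ plus a compact operator applied to $\xi$. As $\xi(p_0)=0$, it is Fredholm of index zero. By elliptic regularity and proposition \ref{apriori}(1),(2), the set of zeros $(u,s)$ is compact. So Smale's degree modulo $2$ of $\mathcal G_s$ at $0$ is defined, and it does not depend on $s$ \cite{sm}.

By proposition \ref{apriori}(3), the only possible zero of $\mathcal G_0$ is $u=1$. It has $\lambda=\Phi(0)<\Lambda$, and the derivative there is the isomorphism $\Delta$. Thus the degree is $1$, and $\mathcal G_1$ has a zero $u$. For this zero $(\phi u)^{-1}d(\phi u)=A=0$. Hence $\phi=\phi_0u^{-1}$ is null-homotopic. This settles case (I).

In cases (II) and (III) we have $\phi^2=1$, and so $\phi^{-1}\omega\phi=-\omega$. Since $\phi$ is null-homotopic, $\iota(u)=\phi u\phi_0$ is an involution of $\mathcal M$. At $s=\frac12$ it changes $A$ into $\phi_0A\phi_0$, by (\ref{A}). So it preserves $a$ and $\lambda$, and
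$$\mathcal G_{1/2}(\iota u)=\phi_0\,\mathcal G_{1/2}(u)\,\phi_0 .$$
Suppose that $\iota$ fixes no zero of $\mathcal G_{1/2}$. We perturb $\mathcal G_{1/2}$ by a finite sum
$$\sum_lt_l\big\{\chi_l(u)\,\xi_l+\chi_l(\iota u)\,\phi_0\xi_l\phi_0\big\}.$$
Here each $\chi_l$ is a cut-off function whose support is disjoint from its image under $\iota$. By compactness, we can choose the $\chi_l$ and the vectors $\xi_l$ so that these terms span the cokernel at every zero. By Sard's theorem, for almost all small $(t_l)$ the perturbed map has only regular zeros near the original ones. They occur in pairs $\{u,\iota u\}$, so the degree is $0$. This is a contradiction.

Hence $\iota u=u$ for some $u\in\mathcal M$, that is, $\phi=u\phi_0u^{-1}$. The points $f(p)$ and $u(p)\cdot f(p_0)$ then have the same geodesic symmetry for every $p$, and they agree at $p_0$. The map that sends a point to its symmetry is an immersion, so they agree everywhere by connectedness. As $u$ is null-homotopic, so is $f$.\qed

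\section{Lie groups and Hermitian symmetric spaces}

\noindent{\em Proof of theorem \ref{t2}.} We replace $n$ by $\min\{m,n\}$, and take $\Phi=\tr$ and $\sigma=\frac{n-1}4$. Then $T=I$, $h=0$ and $x=|A|^2$. Since $\Lambda=\frac n4$ and $m\geq4$, (\ref{ad1}) holds. By (\ref{ad}),
$$\mathcal Q=\sum_{i,j}\big(|A_i\wedge A_j|^2-\tfrac14|[A_i,A_j]|^2\big)\geq0 .$$
By (\ref{Fg}) we have $|Z|^2\leq\sigma x$, and by (\ref{Fs}) we have $\mathcal H\leq c^2n(n-1)/16$. Since $\zeta\geq\frac{n-1}2$, lemma \ref{pair} gives $|\mathcal F|\leq\zeta(x+|w|^2)$. Therefore
$$\mathcal N\geq\tfrac1{16}(n-1)(m-c^2n)>0,$$
and proposition \ref{homot} applies.\qed\\[3mm]
{\em Remark.} Condition (\ref{ad1}) also holds for $(m,n)=(3,2)$. So this proof covers all maps with $\dil(f)\leq1$ into $S^2$ when $m\geq3$, and into $S^3$ when $m\geq4$.

\section{The case $\Sigma_2=S^n$}

In case (III) the sectional curvature of $G$ reaches $2$, and $\mathcal Q$ can be negative for $\Phi=\tr$. However, the curvature exceeds $1$ only in few directions. The next lemma is the eigenvalue lemma behind the DDVV inequality for skew-symmetric matrices \cite{ge}. We include its short proof.

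\begin{lemma}\label{comm}
If $\xi,\xi_1,\dots,\xi_k\in\mathfrak{so}(n+1)$ are orthonormal, the numbers $\big(\frac14|[\xi,\xi_i]|^2-1\big)_+$ are at most $1$, and their sum is at most $2$.
\end{lemma}
\noindent{\em Proof.} Let $\pm2\sqrt{-1}\,\beta_i$ be the nonzero eigenvalues of $\xi$, with $\beta_i>0$ and $\sum\beta_i^2=1$. The eigenvalues of $-\frac14(\ad\,\xi)^2$ that exceed $1$ have the form $(\beta_i+\beta_j)^2\leq2$, and each such pair $i<j$ contributes multiplicity $2$. So it suffices to show that $\sum((\beta_i+\beta_j)^2-1)\leq1$, where the sum is over these pairs.

No two of the pairs are disjoint, so they form a triangle or a star. For a triangle, $\sum(\beta_i+\beta_j)^2\leq4$. For a star with center $1$ and $l$ edges, $2\beta_1\beta_j\leq\beta_1^2/l+l\beta_j^2$ gives $\sum(\beta_1+\beta_j)^2\leq l+1$.\qed\\

This suggests adding to $\tr\,\Gamma$ the three largest eigenvalues of $\Gamma$, in a smoothed form. Let $m\geq4$, $\epsilon>0$, and
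$$\mathcal K=\{R=R^T:\ 0\leq R\leq I,\ \tr R=3\},\qquad\Psi_0(\Gamma)=\max_{R\in\mathcal K}\big\{\la R,\Gamma\ra+\tfrac\epsilon2(3-|R|^2)\big\}.$$
The function $\Psi_0$ is convex and invariant, and $\Psi_0(0)<\frac32\epsilon$. Its gradient is the nearest point projection of $\Gamma/\epsilon$ onto $\mathcal K$. Convolution with a radial mollifier of small support gives a smooth invariant function $\Psi\geq\Psi_0$ with
$$\Psi'\in\mathcal K,\qquad0\leq\Psi''\leq1/\epsilon,\qquad\Psi(0)\leq\tfrac32\epsilon .$$
For a constant $\kappa\geq1$ we take
$$\Phi(\Gamma)=\kappa\big(\tr\,\Gamma+\Psi(\Gamma)\big).$$
Since $|R|^2\leq3$ on $\mathcal K$, we have $\Psi\geq\la\Psi',\Gamma\ra$. So $\Phi$ satisfies the assumptions of section 3, and $0\leq h\leq\frac32\kappa\epsilon$.

We work in a frame that diagonalizes $\Gamma$. Let $r_j$ be the eigenvalues of $\Psi'(\Gamma)$, so that $\tau_j=\kappa(1+r_j)$. Set
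$$t=\sum_j\gamma_j,\qquad y_j=\tau_j\gamma_j,\qquad\theta=\max_jy_j/x\in[\tfrac1m,1],$$
with $\theta=1$ if $x=0$. Note that $x=\sum y_j$.

\begin{lemma}\label{est}
The following inequalities hold, and remain true if $n$ is increased:
\begin{align}
\mathcal Q&\geq h^2+hx+\tfrac32\epsilon(1-3\theta)_+\,x+(1-\tfrac1\kappa)(1-\theta)x^2,\label{e1}\\
|Z|^2&\leq\tfrac14\kappa(n+2)x,\label{e2}\\
\mathcal H&\leq\tfrac1{16}\kappa(n-1)(n+3)+\tfrac3{16\epsilon}x,\label{e3}\\
|\mathcal F|&\leq\tfrac12\sqrt{(n-1)(n+\tfrac34)\big(1-\max\{\tfrac1m,\theta^2\}\big)}\;x+2|w||Z|.\label{e4}
\end{align}
If $n\leq m-1$, then also
\begin{equation}\label{e5}
|\mathcal F|\leq(\tfrac m2-1+6\theta)x+\tfrac12\kappa m|w|^2 .
\end{equation}
\end{lemma}
\noindent{\em Proof.} We may assume $x>0$ in (\ref{e1}). Put $k_{ij}=(\frac14|[\hat A_i,\hat A_j]|^2-1)_+$. By lemma \ref{comm}, this symmetric matrix has zero diagonal, entries in $[0,1]$, and row sums at most $2$. We have
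$$\mathcal C\leq\sum_jy_j\Big(t-\gamma_j+\sum_ik_{ij}\gamma_i\Big),\qquad|T\Gamma|^2\leq2\kappa\sum_jy_j\gamma_j .$$
Therefore
$$\kappa\,\mathcal C+|T\Gamma|^2\leq\kappa x\Big(t+\sum_ir_i'\gamma_i\Big),\qquad r_i'=\frac1x\Big(y_i+\sum_jk_{ij}y_j\Big).$$
Here $0\leq r_i'\leq\min\{1,3\theta\}$ and $\sum r_i'\leq3$. We increase the $r_i'$ within these bounds until their sum is $3$. They then define an element $R'\in\mathcal K$ with $3-|R'|^2\geq3(1-3\theta)_+$. By the definition of $\Psi_0$,
$$\mathcal C\leq\tfrac1\kappa(x\Phi-|T\Gamma|^2)-\tfrac32\epsilon(1-3\theta)_+\,x .$$
Since $\mathcal Q=h\Phi+(x\Phi-|T\Gamma|^2)-\mathcal C$ and $|T\Gamma|^2\leq\theta x^2$, we get (\ref{e1}).

For a unit vector $X$, the Cauchy--Schwarz inequality and (\ref{Fg}) give
$$Z(X)^2\leq x\,T_{jl}\la F(X,e_j),F(X,e_l)\ra\leq\tfrac14\kappa(n-1+3)x,$$
which is (\ref{e2}). Similarly, by (\ref{Fs}) the first term of (\ref{H}) contributes at most $\frac1{16}\kappa(n-1)(n+3)$ to $\mathcal H$. For the second term let $B_{ijl}=\la F_{ij},A_l\ra$. This tensor is skew in $i,j$, so
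$$0\leq\sum(B_{ijl}+B_{jli}+B_{lij})^2=3|B|^2-6\sum B_{ijl}B_{ilj}.$$
Together with (\ref{orth}), this gives $\sum(B_{ijl}+B_{ilj})^2\leq3|B|^2\leq\frac32t$. So the second term contributes at most $\frac\kappa{8\epsilon}\cdot\frac32t\leq\frac3{16\epsilon}x$, and (\ref{e3}) follows.

By (\ref{Fb}),
$$\big|\tfrac12\la F_{ij},[A_i,P_j]\ra\big|\leq\sum_{i\neq j}|F_{ij}|\frac{\tau_i+\tau_j}{2\sqrt{\tau_i\tau_j}}\sqrt{y_iy_j},\qquad\frac{(\tau_i+\tau_j)^2}{4\tau_i\tau_j}\leq1+\frac{r_i+r_j}8 .$$
By (\ref{Fs}), $\sum|F_{ij}|^2(1+\frac18(r_i+r_j))\leq\frac14(n-1)(n+\frac34)$. Also $\sum_{i\neq j}y_iy_j\leq(1-\max\{\frac1m,\theta^2\})x^2$. Now the Cauchy--Schwarz inequality gives (\ref{e4}).

Finally, let $\varrho=\sum r_j\gamma_j$. Then $x=\kappa(t+\varrho)$ and $\kappa\varrho\leq3\theta x$. Since the $r_j$ and the $\gamma_j$ are ordered in the same way, $\varrho\geq3t/m$. We split $\mathcal F$ according to $T=\kappa I+\kappa\Psi'$. We estimate the first part by lemma \ref{pair}, and the second by (\ref{Fb}) and $\sum r_j\sqrt{\gamma_j}\leq\sqrt{3\varrho}$. This gives
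\begin{align*}
\kappa^{-1}|\mathcal F|&\leq\tfrac{m-2}2(t+|w|^2)+\tfrac12\sqrt{mt}\sqrt{3\varrho}+|w|\sqrt{3\varrho}\\
&\leq\tfrac{m-2}2(t+\varrho)+2\varrho+\tfrac m2|w|^2,
\end{align*}
which implies (\ref{e5}).\qed

\begin{proposition}\label{k3}
If $2\leq n\leq m-3$, the choice $\kappa=1$, $\epsilon=\frac14$, $\sigma=\frac{m-1}4$ is admissible.
\end{proposition}
\noindent{\em Proof.} Here $\Lambda=\frac m4$, $\zeta=\frac{m-1}2$ and $h\leq\Phi(0)\leq\frac38$, so (\ref{ad1}) holds. We use lemma \ref{est} with $m-3$ in place of $n$. It gives $\mathcal Q\geq h^2$, $|Z|^2\leq\sigma x$ and $\mathcal H\leq\frac1{16}m(m-4)+\frac34x$. We also have
$$2|w||Z|\leq\zeta|w|^2+\tfrac12x,\qquad m(m-\tfrac72)^2-(m-1)(m-4)(m-\tfrac94)=\tfrac14(m-6)^2 .$$
So (\ref{e4}) gives $|\mathcal F|\leq(\frac m2-\frac54)x+\zeta|w|^2$. The terms in $x$ and $|w|^2$ now cancel, and
$$\mathcal N\geq\tfrac{3m}{16}-\tfrac m2h+h^2\geq\tfrac9{64}.$$
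\qed

\begin{proposition}\label{k1}
If $m$ is large enough and $2\leq n\leq m-1$, the choice $\kappa=1+\frac{400}m$, $\epsilon=1$, $\sigma=\frac{m+1}4+200$ is admissible.
\end{proposition}
\noindent{\em Proof.} Condition (\ref{ad1}) holds for large $m$. Lemma \ref{est}, with $m-1$ in place of $n$, gives $\mathcal Q\geq h^2$ and $|Z|^2\leq\sigma x$. We have $\zeta=\frac m2-201$ and $\frac m4\sigma-\frac1{16}\kappa(m^2-4)\geq(25+\frac1{16})m$. So by (\ref{e3}),
\begin{equation}\label{N}
\mathcal N\geq\big\{\zeta(x+|w|^2)-|\mathcal F|-\tfrac3{16}x\big\}+(25+\tfrac1{16})m-(\tfrac m2+201)h+\mathcal Q .
\end{equation}
Let $\eta>0$ be a small absolute constant.

Assume first that $\theta\geq\eta$ or $|w|^2\geq\eta x$. Then $\sqrt{1-\theta^2}\,x\leq(1-\eta')(x+|w|^2)$, where $\eta'>0$ depends only on $\eta$. By (\ref{e4}),
$$|\mathcal F|\leq\big(\tfrac m2(1-\eta')+\sqrt\sigma\big)(x+|w|^2).$$
For large $m$ the expression in braces in (\ref{N}) is then nonnegative. Since $h\leq2$, we get $\mathcal N\geq m$.

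Assume now that $\theta<\eta$ and $|w|^2<\eta x$, and put $X=x/m$. Below, $o(1)$ tends to zero as $\eta\to0$ and $m\to\infty$, uniformly in all other variables. Inserting (\ref{e1}) and (\ref{e5}) in (\ref{N}),
$$\frac{\mathcal N}m\geq400X^2-200X+25+\tfrac1{16}-\tfrac3{16}X+\tfrac32X+h(X-\tfrac12)-o(1)(1+X^2).$$
Since $0\leq h\leq\frac32+o(1)$, we may replace $\frac32X$ by $hX$. With $Y=X-\frac14$ this gives
\begin{align*}
\frac{\mathcal N}m&\geq400Y^2+(2h-\tfrac3{16})Y+\tfrac1{64}-o(1)(1+Y^2)\\
&\geq400Y^2-3|Y|+\tfrac1{64}-o(1)(1+Y^2).
\end{align*}
The quadratic has discriminant $9-25<0$, so it is bounded below by a positive multiple of $1+Y^2$. Choosing first $\eta$ small and then $m$ large, we get $\mathcal N\geq\delta>0$ in both cases.\qed\\[4mm]
{\em Proof of theorem \ref{t1}.} If $n=1$, $f$ is null-homotopic because $\pi_1(\Sigma_1)$ is finite. If $f$ is not surjective, and in particular if $m<n$, it is null-homotopic as well.

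Suppose that $m=n$ and $f$ is surjective. Its Jacobian is at most $1$, and $Vol(\Sigma_1)\leq Vol(S^n)$ by Bishop's theorem. So the volumes are equal, $\Sigma_1$ is a unit sphere, and $\lambda_i\lambda_j=1$ everywhere for all $i\neq j$. Then $f$ is a covering, hence a diffeomorphism. If $n\geq3$, all the $\lambda_i$ equal $1$. This is case (2).

Suppose that $m>n\geq2$. For $n\leq3$ we use the remark in section 6. For $m-n\geq3$ we use propositions \ref{k3} and \ref{homot}. For $n\geq n_0$, with $n_0$ large enough, we use propositions \ref{k1} and \ref{homot}.\qed\\[4mm]
{\em Proof of corollary \ref{c1}.} The quotient $\dil(f)/\min Ricci_1$ does not change when $g_1$ is rescaled. So the first inequality follows from theorem \ref{t1}. If $(m,n)$ is exceptional, we compose $f$ with the projection $\Sigma_1\times S^2(r)\to\Sigma_1$. The new map is not null-homotopic, and it has the same $2$-dilation. For small $r$ the minimum of the Ricci curvature is unchanged. As $(m+2)-n\geq3$, the first inequality applies in dimension $m+2$, and it gives the second.\qed

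\begin{thebibliography}{99}\small
\bibitem{an} B. Andrews, Pinching estimates and motion of hypersurfaces by curvature functions, J. Reine Angew. Math. 608 (2007).
\bibitem{ass} R. Assimos, A. Savas-Halilaj and K. Smoczyk, Graphical mean curvature flow with bounded bi-Ricci curvature, arXiv:2201.05523.
\bibitem{elmp} M. Egidi, S. Liu, F. M\"unch and N. Peyerimhoff, Ricci curvature and eigenvalue estimates for the magnetic Laplacian on manifolds, arXiv:1608.01955.
\bibitem{ge} J. Ge, DDVV-type inequality for skew-symmetric matrices and Simons-type inequality for Riemannian submersions, Adv. Math. 251 (2014).
\bibitem{gr} M. Gromov, Carnot--Carath\'eodory spaces seen from within, in: Sub-Riemannian Geometry, Progr. Math. 144, Birkh\"auser, 1996.
\bibitem{gu} L. Guth, Contraction of areas vs.\ topology of mappings, Geom. Funct. Anal. 23 (2013).
\bibitem{ll} K.-W. Lee and Y.-I. Lee, Mean curvature flow of the graphs of maps between compact manifolds, Trans. Amer. Math. Soc. 363 (2011).
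\bibitem{ltw} M.-C. Lee, L.-F. Tam and J. Wan, Rigidity of area non-increasing maps, arXiv:2312.10940.
\bibitem{lw} M.-C. Lee and J. Wan, Rigidity of contracting map using harmonic map heat flow, arXiv:2306.12258.
\bibitem{ls} G. Li and I. M. C. Salavessa, Mean curvature flow of spacelike graphs, Math. Z. 269 (2011).
\bibitem{lsw} Y. Li, G. Su and X. Wang, Spectral flow, Llarull's rigidity theorem in odd dimensions and its generalization, Sci. China Math. 67 (2024).
\bibitem{lin} F.-H. Lin, On nematic liquid crystals with variable degree of orientation, Comm. Pure Appl. Math. 44 (1991).
\bibitem{lla} M. Llarull, Sharp estimates and the Dirac operator, Math. Ann. 310 (1998).
\bibitem{ss} A. Savas-Halilaj and K. Smoczyk, Homotopy of area decreasing maps by mean curvature flow, Adv. Math. 255 (2014).
\bibitem{sm} S. Smale, An infinite dimensional version of Sard's theorem, Amer. J. Math. 87 (1965).
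\bibitem{ttw} C.-J. Tsai, M.-P. Tsui and M.-T. Wang, A new monotone quantity in mean curvature flow implying sharp homotopic criteria, arXiv:2301.09222.
\bibitem{tw} M.-P. Tsui and M.-T. Wang, Mean curvature flows and isotopy of maps between spheres, Comm. Pure Appl. Math. 57 (2004).
\bibitem{u} K. Uhlenbeck, Connections with $L^p$ bounds on curvature, Comm. Math. Phys. 83 (1982).
\bibitem{w} M.-T. Wang, Long-time existence and convergence of graphic mean curvature flow in arbitrary codimension, Invent. Math. 148 (2002).
\end{thebibliography}

\end{document}
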